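\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bfG}{\mathbf{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\frc}{\mathfrak{c}}
\newcommand{\bs}{\backslash}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Sd}{\operatorname{Sd}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{rem}[theorem]{Remark}

\begin{document}

\title[Higher property T by pushing chains to infinity]{Higher property T of lattices\\ by pushing chains to infinity}
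\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 22D10, 22E40; Secondary 20J06, 20F65}
\keywords{higher property T, group cohomology, lattices, Tits building}

\begin{abstract}
We give a short proof of the theorem of Bader and Sauer that a lattice in a simple group of rank $r$ has property $(T_{r-1})$. Below the rank, a chain can be pushed a distance $T$ towards the Tits boundary at a cost polynomial in $T$, while matrix coefficients decay exponentially in $T$. This yields a contracting chain map on a Rips complex of the lattice. One argument covers archimedean and non-archimedean fields, and uniform and non-uniform lattices. It uses no classification of representations, no reduction theory and no filling functions.
\end{abstract}
\maketitle

\section{Introduction}

The aim of this paper is to derive higher property T of lattices directly from the decay of matrix coefficients, the estimate that underlies classical property T in higher rank. We prove the following theorem, which is the main result of \cite{BS23} and appears as Theorem~1 in \cite{BS25}.

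\begin{theorem}[Bader--Sauer]\label{thm:main}
Let $F$ be a local field of characteristic $0$, let $\bfG$ be a connected almost $F$-simple group of $F$-rank $r$, and let $\Gamma$ be a lattice in $G=\bfG(F)$.
\begin{enumerate}
\item If $F$ is archimedean and $\Gamma$ lies in the identity component $G^\circ$, then $\Gamma$ has property $(T_{r-1})$.
\item If $F$ is non-archimedean, then $\Gamma$ has property $[T_{r-1}]$, and hence $(T_{r-1})$.
\end{enumerate}
\end{theorem}

\begin{defn}[{\cite[Definition 1.1]{BS23}}]
A countable group $\Gamma$ has property $[T_n]$ if $H^1(\Gamma,V),\dots,H^n(\Gamma,V)$ vanish for all unitary representations $V$. If this is required only when $V^\Gamma=0$, one speaks of property $(T_n)$.
\end{defn}

\begin{rem}\label{rem:connected}
We have $G=G^\circ$ in (1) if $F=\bbC$ or if $\bfG$ is simply connected. Connectedness is assumed in \cite[Theorem A]{BS23}, and it has to be understood in \cite[Theorem 1]{BS25} too. Indeed, for $m\ge3$ the K\"ahler class is a non-zero element of $H^2(\mathrm{Sp}_{2m}(\bbZ),\bbC)$ which is negated by similitudes of multiplier $-1$. So the lattice $\mathrm{GSp}_{2m}(\bbZ)/\{\pm1\}$ in $\mathrm{PGSp}_{2m}(\bbR)$ has non-zero $H^2$ with coefficients in its sign character. For a lattice outside $G^\circ$ we obtain the vanishing whenever $V^{\Gamma\cap G^\circ}=0$. Lattices in connected almost simple Lie groups with finite center are covered as well; see \S\ref{subsec:general}.
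\end{rem}

The non-archimedean case goes back to Garland \cite{Garland}, with later work by Dymara--Januszkiewicz \cite{DJ} and Grinbaum-Reizis--Oppenheim \cite{GRO}. We know of two proofs in the archimedean case. The one in \cite{BS23} starts from the theory of cohomological irreducible representations \cite{BW,VZ} and reaches general representations of $G$ by direct integrals and ultrapowers. The one by Bader, Bader, Bader and Sauer \cite{BBBS}, which also treats $L^p$-coefficients, replaces this by an induction over Levi subgroups, using the opposition complex. Both then pass to non-uniform lattices through polynomial cohomology and the theorem of Leuzinger and Young on filling functions of arithmetic groups \cite{LY}.

None of these tools is used below. Apart from standard facts on simple groups and their buildings, we need only the decay of matrix coefficients (Theorem~\ref{thm:decay}). From it we deduce a statement about one Rips complex of $\Gamma$.

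Let $G$ act on its symmetric space or Bruhat--Tits building $X$ with base point $o$, and put $d(g,h)=d(go,ho)$ for $g,h\in G$. The Rips complex $R_t$ has as $j$-simplices the tuples in $\Gamma^{j+1}$ of diameter at most $t$. They form finitely many free $\Gamma$-orbits. Let $C^j(R_t,V)$ be the Banach space of $\Gamma$-equivariant $V$-valued functions on them, with the supremum norm.

\begin{theorem}\label{thm:contraction}
Let $\Gamma$ be a lattice in $\bfG(F)$, where $\bfG$ is simply connected and almost $F$-simple of rank $r\ge2$, and $F$ is a local field of characteristic other than $2$. For every large $t$ there is a $\Gamma$-equivariant, augmentation preserving chain map
\[ \Psi\colon C_j(R_t;\bbR)\to C_j(R_t;\bbR),\qquad 0\le j\le r-1, \]
such that $\Psi^*$ has norm at most $1/2$ on $C^j(R_t,V)$ for every unitary representation $V$ with $V^\Gamma=0$.
\end{theorem}

The operator $1-\Psi^*$ is thus invertible, and it sends cocycles of $\Gamma$ to coboundaries. Property $(T_{r-1})$ follows in a few lines. In particular, it holds for these lattices also in odd characteristic, which confirms part of the expectation in \cite[Remark 3]{BS25}.

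Here is the idea. The Tits building of $G$ is $(r-2)$-connected. So a simplex of dimension less than $r$ can be assigned a chain in the building, compatibly with faces. Moving the simplex a distance $T$ in the directions of this chain produces polynomially many small simplices, all far from the original one. After averaging, a cochain has size $e^{-\delta T}$ on each of them, and the exponential beats the polynomial. If $\Gamma$ is non-uniform, an exponentially small proportion of the random choices ends high in the thin part. We reject these choices, one dimension at a time.

The closest earlier work is that of Leuzinger and Young \cite{LY}. The idea of coning with random chambers at infinity, mapping the cones into $X$ along geodesic rays, and using mixing to stay near the thick part is theirs. They use it to fill cycles. What we add is that a crude form of this construction already contracts unitary cochains, and that rejecting bad choices removes the need for a retraction to the thick part. The connectivity of the Tits building was used for vanishing of bounded cohomology by Monod \cite{Monod}. Lemma~\ref{lem:cone} is the Solomon--Tits theorem with bounded cones, as in \cite{LMM}. The tensor square in Lemma~\ref{lem:mixing} is a familiar device \cite{Cowling,Nevo}, and the tail estimate there is well known, cf.\ \cite{KM,dlS}. The rejection step is the method of conditional expectations \cite{ES}.

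We fix the setting in \S\ref{sec:setting}. In \S\ref{sec:push} we construct the pushing map on $G$. In \S\ref{sec:lattices} we prove Theorem~\ref{thm:contraction} and then Theorem~\ref{thm:main}.

\section{Geometry and decay}\label{sec:setting}

In this section we collect the standard facts that we use and derive a pointwise form of mixing.

\begin{convention}\label{conv}
Until \S\ref{subsec:general}, the groups $G=\bfG(F)$ and $\Gamma$ are as in Theorem~\ref{thm:contraction}. The letters $C$ and $N$ denote constants depending only on $G$ and $\Gamma$, which may increase from line to line.
\end{convention}

\subsection{The space and its boundary}\label{subsec:geometry}

We refer to \cite{AB,BH,Tits} for the following. The space $X$ is a proper CAT(0) space on which $G$ acts properly and cocompactly. We take $o$ to be a special vertex if $X$ is a building, and write $K$ for its stabilizer. The visual boundary of $X$ is the Tits building $\Delta$, which has dimension $r-1$. The action of $G$ on $\Delta$ is type preserving and strongly transitive. The rays from a point of $X$ to a simplex of $\Delta$ fill a convex Euclidean sector, whose edges meet at angles at most $\pi/2$.

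We scale the metric so that every point of $X$ is within distance $1$ of $Go$, and fix a Borel map $\ell\colon X\to G$ with $d(\ell(x)o,x)\le1$. Put $|g|=d(o,go)$ and $B_R=\{g:|g|\le R\}$. These sets are compact, symmetric and bi-$K$-invariant, and their volume grows at most exponentially. We normalize the Haar measure so that $B=B_1$ has measure $1$. The invariant probability measure on $\Gamma\bs G$ is denoted by $\mu$. The \emph{height} of $g\in G$ is $\hgt(g)=d(g,\Gamma)$.

\subsection{Matrix coefficients}

\begin{theorem}[\cite{HM}, \cite{Cowling}, \cite{Oh}]\label{thm:decay}
There are $C,\delta>0$ with the following property. If $\rho$ is a unitary representation of $G$ without non-zero invariant vectors, then its matrix coefficients vanish at infinity, and for $K$-invariant vectors $v,w$,
\[ |\langle\rho(y)v,w\rangle|\le Ce^{-\delta|y|}\norm v\norm w\qquad(y\in G). \]
\end{theorem}

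The first assertion is the Howe--Moore theorem. The second is \cite[Theorem 1.1]{Oh} for the strongly orthogonal system consisting of the highest root.

Let $V$ be a separable unitary representation of $\Gamma$. For a bounded $\Gamma$-equivariant Borel map $f\colon G\to V$ and $\phi\in L^1(G)$ we define, at every $g\in G$,
\[ \rho(y)f(g)=f(gy),\qquad \rho(\phi)f(g)=\int_G\phi(h)f(gh)\,dh. \]
The completion of these maps in the $L^2(\mu)$-norm is the induced representation $\calH$. Its invariant vectors are the constant maps with values in $V^\Gamma$. Let $\calH_0$ be their orthogonal complement.

\begin{lemma}\label{lem:mixing}
There are $C,a,\delta>0$, independent of $V$, such that the following hold.
\begin{enumerate}
\item $\mu\{\hgt>t\}\le Ce^{-\delta t}$ for all $t\ge0$.
\item If $f\in\calH_0$ is bounded by $1$ and $0\le\phi_1,\phi_2,\phi_3\le1_B$, then for all $g,y\in G$,
\[ \norm{\rho(\phi_1)\rho(\phi_2)\rho(y)\rho(\phi_3)f(g)}\le Ce^{a\hgt(g)-\delta|y|}. \]
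\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $t\ge3$ and choose $y$ with $t-3\le|y|\le t-1$. The sets $E=\{\hgt\le1\}$ and $E'=\{\hgt>t\}$ in $\Gamma\bs G$ are $K$-invariant, and $Ey\cap E'=\emptyset$. Apply Theorem~\ref{thm:decay} to $1_{E'}-\mu(E')$ and $1_E-\mu(E)$. This gives $\mu(E)\mu(E')\le Ce^{-\delta|y|}$, and $\mu(E)>0$.

(2) The representation $\tilde\rho=\rho\otimes\bar\rho$ on $\calH_0\otimes\bar\calH_0$ has no invariant vectors, since its coefficients vanish at infinity. Put $f'=\rho(\phi_2)\rho(y)\rho(\phi_3)f$. For a unit vector $w\in\calH_0$, the Cauchy--Schwarz inequality gives
\[ |\langle f',w\rangle|^2\le\int_B\int_B|\langle\rho(hyh')f,w\rangle|^2\,dh\,dh'
=\bigl\langle\tilde\rho(y)\tilde\rho(1_B)(f\otimes\bar f),\ \tilde\rho(1_B)(w\otimes\bar w)\bigr\rangle. \]
The vectors $\tilde\rho(1_B)(f\otimes\bar f)$ and $\tilde\rho(1_B)(w\otimes\bar w)$ are $K$-invariant. After halving $\delta$ we get $\norm{f'}_\calH\le Ce^{-\delta|y|}$.

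Translating by $\Gamma$, we may assume $|g|=\hgt(g)$. The fibers of $gB\to\Gamma\bs G$ then have at most $\#(\Gamma\cap B_{2|g|+2})\le Ce^{2a|g|}$ points, for a suitable $a$. Hence
\[ \norm{\rho(\phi_1)f'(g)}^2\le\int_{gB}\norm{f'(h)}^2\,dh\le Ce^{2a\hgt(g)}\norm{f'}_\calH^2.\qedhere \]
\end{proof}

We keep these values of $a$ and $\delta$ from now on.

\section{Pushing chains to infinity}\label{sec:push}

In this section we construct a $G$-equivariant chain map that moves simplices far away at polynomial cost, and we show that its average is small on cochains. \emph{Throughout \S\ref{sec:push} and \S\ref{subsec:proofcontraction}, all simplices have dimension at most $r-1$.}

\subsection{Chains and subdivision}

A $j$-simplex in a set $S$ is a tuple in $S^{j+1}$. We write $C_j(S)=\bbZ[S^{j+1}]$, with the usual boundary $\partial=\sum(-1)^i\partial_i$. The empty simplex spans $C_{-1}(S)$, and all chain maps fix it. We say that a linear map is \emph{Borel with at most $M$ terms} if it is given as $\sigma\mapsto\sum_{k=1}^M n_k(\sigma)\tau_k(\sigma)$, with Borel maps $n_k$ to $\{0,\pm1\}$ and $\tau_k$ to simplices. The \emph{terms} of the image of $\sigma$ are the $\tau_k(\sigma)$ with $n_k(\sigma)\ne0$. For equivariant maps we take this presentation to be equivariant.

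Write $g*\sigma$ for the simplex $\sigma$ with $g$ added as a first vertex, so that $\partial(g*\sigma)=\sigma-g*\partial\sigma$. Suppose that a \emph{center} $z(\sigma)\in G$ is assigned to each simplex in a family that is closed under faces. The formula
\[ b_z(\sigma)=z(\sigma)*b_z(\partial\sigma) \]
defines a chain map, the barycentric subdivision with centers $z$. Its terms are the $(j+1)!$ simplices $(z(\sigma_j),\dots,z(\sigma_0))$, one for each flag of faces $\sigma=\sigma_j\supset\dots\supset\sigma_0$.

Put $D=2^r+1$. A simplex in $G$ is \emph{small} if its diameter is at most $D$.

\begin{lemma}\label{lem:sd}
For every large $R$ there is a $G$-equivariant Borel chain map $\Sd_R$ of $C_\bullet(G)$ with at most $R^N$ terms and the following property. If $\diam\sigma\le R$ and the vertices of $\sigma o$ lie in a convex set $Y\subset X$, then the terms of $\Sd_R\sigma$ are small and lie within distance $N\log R$ of $Y$.
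\end{lemma}

\begin{proof}
Put $x(g_0)=g_0o$. For $\sigma=(g_0,\dots,g_j)$ let $x(\sigma)$ be the midpoint of $g_0o$ and $x(g_1,\dots,g_j)$. The value of a convex function at $x(\sigma)$ is at most a weighted mean of its values at the $g_io$, with weights at least $2^{-j}$. So $d(x(\sigma),g_io)\le q\diam\sigma$, where $q=1-2^{1-r}$. By convexity again, $d(x(\sigma),x(\sigma'))\le q\diam\sigma$ for every face $\sigma'$.

Take the equivariant centers $z(\sigma)=g_0\ell(g_0^{-1}x(\sigma))$. The terms of $b_z\sigma$ have diameter at most $q\diam\sigma+2$. They lie in the $1$-neighborhood of $Y$, which is again convex. Let $k$ be minimal with $q^kR\le1$ and put $\Sd_R=b_z^k$. There are at most $(r!)^k$ terms, and they have diameter at most $1+2/(1-q)=D$.
\end{proof}

\subsection{The role of the rank}

The bound on the dimension comes from the next lemma. Let $\Delta^0$ be the vertex set of $\Delta$. Ordering vertices by type, we regard the augmented simplicial chain complex $C_\bullet^\Delta$ as a subcomplex of $C_\bullet(\Delta^0)$.

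\begin{lemma}\label{lem:cone}
There is a $G$-equivariant Borel chain map $\theta\colon C_j(G)\to C_j^\Delta$, $j\le r-1$, with at most $C$ terms.
\end{lemma}

\begin{proof}
Fix a chamber $\frc$ with stabilizer $P$ and an apartment $\Sigma\cong S^{r-1}$ containing it. Every $P$-orbit of simplices meets $\Sigma$ exactly once. For a simplex $\tau$ of $\Sigma$, let $\Sigma_\tau$ be the intersection of the half-apartments of $\Sigma$ that contain $\frc$ and $\tau$. It is either all of $\Sigma$ or contractible, so it is $(r-2)$-connected. If $p\in P$ fixes $\tau$, then the convex subcomplex $\Sigma\cap p\Sigma$ contains $\Sigma_\tau$. So $p^{-1}$ maps $\Sigma_\tau$ into $\Sigma$, and therefore fixes it pointwise.

Let $\kappa(\emptyset)$ be a vertex of $\frc$. For $\tau$ in $\Sigma$ of dimension at most $r-2$, choose inductively a chain $\kappa(\tau)$ in $\Sigma_\tau$ that bounds the cycle $\tau-\kappa(\partial\tau)$. By the previous paragraph, $\kappa(p\tau)=p\kappa(\tau)$ is a well defined extension to $\Delta$. It satisfies $\partial\kappa+\kappa\partial=\id$ in degrees at most $r-2$. There are finitely many orbits, and each orbit map has a Borel section. So $\kappa$ is Borel with boundedly many terms. Now define inductively
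\[ \theta(\sigma)=g_0\,\kappa\bigl(g_0^{-1}\theta(\partial\sigma)\bigr)\qquad\text{for }\sigma=(g_0,\dots,g_j).\qedhere \]
\end{proof}

\subsection{The pushing map}

\begin{prop}\label{prop:push}
For every large $T$ there is a $G$-equivariant Borel chain map $\Phi$ of $C_\bullet(G)$ with at most $T^N$ terms and the following property. If $\diam\sigma\le T$, then the terms of $\Phi\sigma$ are small, and each of their vertices has distance between $T$ and $NT$ from each vertex of $\sigma$.
\end{prop}

\begin{proof}
Compose the Alexander--Whitney map, $\id\otimes\theta$ and the Eilenberg--Zilber shuffle product $\times$. This gives the equivariant chain map
\[ \Theta\colon C_j(G)\to C_j(G\times\Delta^0),\qquad
\Theta(g_0,\dots,g_j)=\sum_{i=0}^j(g_0,\dots,g_i)\times\theta(g_i,\dots,g_j). \]
It has boundedly many terms. The vertices of a term are pairs $(g_i,\xi)$, where the $\xi$'s belong to a single simplex $\tau$ of $\Delta$.

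Put $L=4\sqrt r\,T$. Let $x(g,\xi)$ be the point at distance $L$ on the ray from $go$ to $\xi$, and let $e(g,\xi)=g\ell(g^{-1}x(g,\xi))$. The map $e\colon G\times\Delta^0\to G$ is equivariant and Borel. We define
\[ \Phi=\Sd_{4L}\circ\, e_*\circ\Theta. \]
It has at most $T^N$ terms.

Let $\diam\sigma\le T$ and consider a term of $\Theta\sigma$, with associated simplex $\tau$. The points $x(g_0,\xi)$, for $\xi$ a vertex of $\tau$, span a Euclidean simplex $Y$ in the sector from $g_0o$ to $\tau$. A convex combination of at most $r$ unit vectors with non-negative inner products has length at least $1/\sqrt r$. So all points of $Y$ have distance between $4T$ and $L$ from $g_0o$.

The distance between asymptotic rays does not increase, so $d(x(g_i,\xi),x(g_0,\xi))\le T$. Thus $e$ maps our term into the $(T+1)$-neighborhood of $Y$. This is a convex set of diameter at most $4L$. By Lemma~\ref{lem:sd}, for large $T$ the subdivided terms are small and lie within $2T$ of $Y$. Their distance from any $g_i$ is then between $T$ and $L+3T$.
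\end{proof}

\subsection{Averaging}

For a bounded Borel cochain $c\colon G^{j+1}\to V$, put $\Phi^*c=c\circ\Phi$ and
\[ Ac(g_0,\dots,g_j)=\int_{B^{j+1}}c(g_0u_0,\dots,g_ju_j)\,du. \]

\begin{lemma}\label{lem:average}
Suppose $V^\Gamma=0$, and let $c$ be $\Gamma$-equivariant and bounded by $1$. Then for every small simplex $\sigma=(g_0,\dots,g_j)$,
\[ \norm{A^2\Phi^*Ac(\sigma)}\le CT^Ne^{a\hgt(g_0)-\delta T}. \]
\end{lemma}

\begin{proof}
For $s\in G^j$ put $c_s(g)=c(g,gs_1,\dots,gs_j)$. This is an element of $\calH=\calH_0$ bounded by $1$. The substitution $h=u_0$, $s_i'=h^{-1}s_iu_i$ gives
\begin{equation}\label{eq:A}
(Ac)_s=\int_{G^j}\rho(\phi_{s,s'})c_{s'}\,ds',\qquad
\phi_{s,s'}(h)=1_B(h)\prod_{i=1}^j1_B(s_i^{-1}hs_i').
\end{equation}
Here $0\le\phi_{s,s'}\le1_B$, and $\phi_{s,s'}=0$ unless $|s'_i|\le|s_i|+2$ for all $i$. If $s\in B_{D+4}^j$, then Proposition~\ref{prop:push} applied to $(1,s_1,\dots,s_j)$, together with equivariance, gives
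\begin{equation}\label{eq:Phi}
(\Phi^*c)_s=\sum\pm\rho(y)c_{s'},
\end{equation}
with at most $T^N$ summands, each having $|y|\ge T$ and $s'\in B_D^j$.

These formulas hold for all bounded equivariant cochains. Apply \eqref{eq:A} twice, then \eqref{eq:Phi}, then \eqref{eq:A} again. This expresses $A^2\Phi^*Ac(\sigma)$ as an integral, over a parameter set of bounded measure, of at most $T^N$ vectors
\[ \pm\rho(\phi_1)\rho(\phi_2)\rho(y)\rho(\phi_3)c_{s}(g_0),\qquad|y|\ge T. \]
We conclude by Lemma~\ref{lem:mixing}(2).
\end{proof}

\section{Lattices}\label{sec:lattices}

In this section we make the pushing map return to the Rips complex of $\Gamma$, and we draw the cohomological conclusions.

\subsection{Avoiding the thin part: proof of Theorem~\ref{thm:contraction}}\label{subsec:proofcontraction}

Let $t$ be large. Take $\Phi$ from Proposition~\ref{prop:push} with $T=(2a+1)t/\delta$, so that
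\begin{equation}\label{eq:T}
e^{a\hgt(g)-\delta T}\le e^{-t}\qquad\text{whenever }\hgt(g)\le2t.
\end{equation}
Let $\calS$ be the set of all faces of terms of $\Sd_t\sigma$, where $\sigma$ runs through the simplices of $R_t$. It is a finite union of $\Gamma$-orbits. Apply Lemma~\ref{lem:sd} with $Y$ a ball of radius $t$ about a point of $\Gamma o$. We see that the simplices in $\calS$ are small and that their vertices have height at most $2t$.

Let $\nu$ be the law of a product of two independent uniform elements of $B$. It is supported in $B_2$, and its density $1_B*1_B$ is at most $1$.

\medskip
\noindent\emph{Step 1: Bad simplices are rare.}
Call a simplex $\tau$ in $G$ \emph{bad} if $\diam\tau\le D+4$ and some term of $\Phi\tau$ has a vertex of height greater than $t/3$. Let $\chi$ be the indicator function of the bad simplices. Define $\beta=\chi$ in dimension $r-1$, and in lower dimensions
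\begin{equation}\label{eq:beta}
\beta(\tau)=\chi(\tau)+\int_G\beta(h*\tau)\,dh.
\end{equation}
The function $\beta$ is Borel and $\Gamma$-invariant. We claim that
\begin{equation}\label{eq:rare}
\int\beta(gu)\,d\nu(u)\le\eta:=CT^N\bigl(e^{-\delta t/3}+e^{-t}\bigr)\qquad\text{whenever }\hgt(g)\le2t.
\end{equation}
Indeed, on vertices we have
\[ \beta(h)=\sum_{k=0}^{r-1}\int_{B_{D+4}^k}\chi(hs_1,\dots,hs_k,h)\,ds. \]
Fix $s$. By Proposition~\ref{prop:push}, the integrand vanishes unless $\hgt(hy)>t/3$ for one of at most $rT^N$ elements $y$. These elements do not depend on $h$, and $|y|\ge T$. Let $f$ be the indicator function of $\{\hgt>t/3-1\}$. If $\hgt(hy)>t/3$, then $\rho(y)\rho(1_B)f(h)=1$. Hence
\[ \nu\{u:\hgt(guy)>t/3\}\le\rho(1_B)^2\rho(y)\rho(1_B)f(g)\le\mu(f)+Ce^{-t}, \]
by \eqref{eq:T} and Lemma~\ref{lem:mixing}(2) applied to $f-\mu(f)$ with $V=\bbC$. Now Lemma~\ref{lem:mixing}(1) gives \eqref{eq:rare}.

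\medskip
\noindent\emph{Step 2: A random subdivision without bad terms.}
Define $\epsilon$ by $r!\,\epsilon^{-r}\eta=1/2$. Like $\eta$, it is exponentially small in $t$. Let $u_{j,m}$, for $0\le j\le r-1$ and $m\ge1$, be independent random elements with law $\nu$. By induction on $j$ we choose random centers $z(\sigma)$ for the $j$-simplices $\sigma=(g_0,\dots,g_j)$ in $\calS$ such that
\begin{equation}\label{eq:Q}
Q(\sigma):=\sum_{\text{terms $\tau$ of }b_z\sigma}\beta(\tau)\ \le\ (j+1)!\,\epsilon^{-j-1}\eta.
\end{equation}
Namely, $z(\sigma)$ is the first of the candidates $g_0u_{j,1},g_0u_{j,2},\dots$ for which \eqref{eq:Q} holds.

To see that there is one, condition on the $u_{i,m}$ with $i<j$, which determine the centers of all proper faces. We estimate the expected value of $Q(\sigma)$ when a given candidate is used as the center. For $j=0$ it is at most $\eta$, by \eqref{eq:rare}. For $j>0$ the candidate has density at most $1$, so by \eqref{eq:beta} the expected value is at most
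\[ \sum_{i=0}^j\ \sum_{\text{terms $\tau$ of }b_z\partial_i\sigma}\int_G\beta(h*\tau)\,dh\le\sum_{i=0}^jQ(\partial_i\sigma)\le(j+1)!\,\epsilon^{-j}\eta. \]
By Markov's inequality, each candidate is rejected with probability at most $\epsilon$. So almost surely $z$ is defined on all of $\calS$. The rule is $\Gamma$-invariant, so $z$ is $\Gamma$-equivariant.

Since $\chi\le\beta$ and $Q(\sigma)\le1/2$, no term of $b_z\sigma$ is bad. These terms have diameter at most $D+4$. We conclude:
\begin{equation}\label{eq:thick}
\text{for $\sigma\in\calS$, the terms of $\Phi b_z\sigma$ are small, with vertices of height at most $t/3$.}
\end{equation}

\medskip
\noindent\emph{Step 3: Returning to $\Gamma$.}
Choose a $\Gamma$-equivariant Borel map $p\colon G\to\Gamma$ with $d(g,p(g))=\hgt(g)$. The formula
\[ \Lambda(g_0,\dots,g_j)=\int_{B^{j+1}}\bigl(p(g_0u_0),\dots,p(g_ju_j)\bigr)\,du \]
defines an equivariant chain map to the finite real chains on $\Gamma$. For $u\in B$ we have $d(g,p(gu))\le\hgt(g)+2$. So $\Lambda$ sends the terms in \eqref{eq:thick} to combinations of simplices of diameter at most $D+4+2t/3\le t$. Therefore $\Lambda\Phi b_z\Sd_t$ is a random equivariant chain map of $C_\bullet(R_t;\bbR)$. The image of a given simplex has bounded coefficients and lies within a non-random distance of that simplex, hence in a fixed finite set. We may thus define the equivariant chain map
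\[ \Psi=\bbE\bigl[\Lambda\,\Phi\,b_z\Sd_t\bigr]. \]

\medskip
\noindent\emph{Step 4: The norm.}
Let $V^\Gamma=0$ and let $c\in C^j(R_t,V)$ have norm at most $1$. As $c$ takes countably many values, we may assume that $V$ is separable. Extend $c$ by zero to $\Gamma^{j+1}$, and let $\tilde c$ be its pull-back under $p$. Then $c\circ\Lambda=A\tilde c$. So, with $\omega=\Phi^*A\tilde c$,
\[ \Psi^*c=\bbE\bigl[\omega\circ b_z\bigr]\circ\Sd_t,\qquad\sup\norm\omega\le T^N. \]

We compare $z$ with the centers $z_0(g_0,\dots,g_k)=g_0u_{k,1}$, obtained by always taking the first candidate. Let $\sigma=(g_0,\dots,g_j)\in\calS$. Outside an event of probability $2^r\epsilon$, the maps $z$ and $z_0$ agree on all faces of $\sigma$. A term of $b_{z_0}\sigma$ has the form $(g_{i_j}u_{j,1},\dots,g_{i_0}u_{0,1})$. Since $u_{j,1},\dots,u_{0,1}$ are independent with law $\nu$, the expected value of $\omega$ on this term is $A^2\omega(g_{i_j},\dots,g_{i_0})$. Lemma~\ref{lem:average} and \eqref{eq:T} now give
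\[ \norm{\bbE[\omega(b_z\sigma)]}\le CT^N(e^{-t}+\epsilon). \]
The map $\Sd_t$ has at most $t^N$ terms, so $\norm{\Psi^*c}\le Ct^NT^N(e^{-t}+\epsilon)$. This bound does not depend on $V$. It tends to $0$, because $T$ is linear in $t$ and $\epsilon$ is exponentially small. \qed

\subsection{From Theorem~\ref{thm:contraction} to vanishing}\label{subsec:vanishing}

\begin{prop}\label{prop:vanishing}
If $V$ is a unitary representation of $\Gamma$ with $V^\Gamma=0$, then $H^j(\Gamma,V)=0$ for $j\le r-1$.
\end{prop}

\begin{proof}
Let $t$ and $\Psi$ be as in Theorem~\ref{thm:contraction}. The modules $C_j(R_t;\bbR)$ are finitely generated and free over $\bbR\Gamma$, and their union over $t$ is the standard resolution of $\bbR$. So there are $t'>t$ and equivariant maps $H\colon C_j(R_t;\bbR)\to C_{j+1}(R_{t'};\bbR)$ with
\[ \id-\Psi=\partial H+H\partial\qquad\text{for }0\le j\le r-1, \]
where $H=0$ in degree $-1$. If $c$ is a cocycle on $R_{t'}$ of degree $j\le r-1$, then $(1-\Psi^*)(c|_{R_t})=dH^*c$. The operator $1-\Psi^*$ is invertible and commutes with $d$. Hence
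\[ c|_{R_t}=d\,(1-\Psi^*)^{-1}H^*c. \]
In degree $0$ this says that $c|_{R_t}=0$.

We may therefore choose $t_1<t_2<\cdots\to\infty$ such that every cocycle of degree at most $r-1$ on $R_{t_{k+1}}$ is a coboundary on $R_{t_k}$. Let $c$ be a cocycle on $\Gamma$ of degree $1\le j\le r-1$, and write $c=db_k$ on $R_{t_k}$. For $k=2,3,\dots$ in turn, $b_{k+1}-b_k$ is a cocycle on $R_{t_k}$, so it equals some $de$ on $R_{t_{k-1}}$. Extend $e$ by zero and replace $b_{k+1}$ by $b_{k+1}-de$. Now $b_{k+1}=b_k$ on $R_{t_{k-1}}$. So the $b_k$ stabilize on every simplex, and their limit is a primitive of $c$.
\end{proof}

\subsection{Trivial coefficients}

\begin{prop}\label{prop:trivial}
If $F$ is non-archimedean of characteristic $0$, then $\Gamma$ has property $[T_{r-1}]$.
\end{prop}

\begin{proof}
Here $\Gamma$ is cocompact, by a theorem of Tamagawa \cite{Tamagawa}. It acts on the contractible simplicial complex $X$ with finite stabilizers. So for every unitary representation $W$, the complex $C^\bullet(X,W)^\Gamma$ of equivariant simplicial cochains computes $H^\bullet(\Gamma,W)$. There are finitely many orbits of simplices, whence $H^j(\Gamma,V^\Gamma)=H^j(\Gamma,\bbC)\otimes V^\Gamma$. By Proposition~\ref{prop:vanishing}, applied to $(V^\Gamma)^\perp$, it suffices to treat $V=\bbC$.

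Write $L^2(\Gamma\bs G)=\bbC\oplus W$. Sending $c$ to the cochain $\sigma\mapsto(g\mapsto c(g\sigma))$ is an isomorphism
\[ C^\bullet(X,\bbC)^\Gamma\cong C^\bullet(X,L^2(\Gamma\bs G))^G=C^\bullet(X,\bbC)^G\oplus C^\bullet(X,W)^G. \]
A chamber is a strict fundamental domain for $G$ in $X$. So the first summand is the cochain complex of a simplex and has no cohomology in positive degrees. The second is a direct summand of $C^\bullet(X,W)^\Gamma$, by averaging over $G/\Gamma$. The Howe--Moore theorem gives $W^\Gamma=0$. By Proposition~\ref{prop:vanishing}, the second summand has no cohomology in degrees at most $r-1$.
\end{proof}

\subsection{Back to general simple groups}\label{subsec:general}

We now drop Convention~\ref{conv}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $r\le1$ there is nothing to prove. Let $r\ge2$, and let $\widetilde G$ be the group of $F$-points of the simply connected cover of $\bfG$. The map $\widetilde G\to G$ has finite kernel. Its image $G^+$ is an open subgroup of finite index, and $G^+=G^\circ$ if $F$ is archimedean \cite[Chapter I, \S2.3]{Margulis}. The preimage $\widetilde\Gamma$ of $\Gamma$ is a lattice in $\widetilde G$. Restriction and inflation give
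\[ H^j(\Gamma,V)\hookrightarrow H^j(\Gamma\cap G^+,V)\cong H^j(\widetilde\Gamma,V). \]
If $V^{\Gamma\cap G^+}=0$, the last group vanishes for $j\le r-1$ by Proposition~\ref{prop:vanishing}. This proves (1) and its extension in Remark~\ref{rem:connected}. If $F$ is non-archimedean, it vanishes for all $V$ and $1\le j\le r-1$ by Proposition~\ref{prop:trivial}. This proves (2).
\end{proof}

\begin{rem}
Let $\Gamma$ be a lattice in a connected almost simple Lie group of rank $r$ with finite center $Z$, and put $Z_0=\Gamma\cap Z$. Then $H^j(\Gamma,V)=H^j(\Gamma/Z_0,V^{Z_0})$, and $\Gamma/Z_0$ is a lattice in the identity component of the real points of the adjoint group. So $\Gamma$ has property $(T_{r-1})$ by Theorem~\ref{thm:main}(1).
\end{rem}

\end{document}
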